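\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,dsfont}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Fo}{\mathcal{F}_0}
\newcommand{\FM}{\mathcal{F}_{\rm M}}
\newcommand{\eM}{\varepsilon_{\rm M}}
\newcommand{\gS}{\mathfrak{S}}
\newcommand{\dg}{{\rm d}}
\newcommand{\od}{{\rm o}}
\newcommand{\one}{\mathds{1}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Div}{div}
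\DeclareMathOperator{\curl}{curl}
\newcommand{\uTr}{\underline{\Tr}}

\title{On the electrostatics of a doped mean-field quantum crystal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study an insulating crystal in reduced Hartree-Fock theory with Coulomb interaction. Impurities of arbitrary strength are inserted at random, with a small probability that depends on the position. We prove that the ground state energy and the averaged mean-field potential are given, to leading order, by the zero-temperature semiconductor equation. This is a nonlinear Poisson equation with the dielectric matrix of the crystal, in which the two band edges act as obstacles. The error per impurity vanishes with the concentration, uniformly in the size and shape of the doped region. We obtain in particular the depletion approximation for a $p$-$n$ junction, and the first-order term in the energy of a uniformly doped crystal.
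\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The electric properties of an insulator change drastically when a tiny fraction of its atoms is replaced by impurities, called \emph{dopants}. A donor can give an electron to the crystal and an acceptor can take one. If donors and acceptors occupy different regions, charge flows from the former to the latter until it has built up a potential comparable to the band gap. The resulting structure is the \emph{$p$-$n$ junction}.

Since Shockley~\cite{Sho}, such systems have been described by macroscopic equations. The simplest one is the \emph{depletion approximation}. Suppose that the Fermi level of the pure crystal lies at a distance $a$ above the valence band and $b$ below the conduction band, and let $\sigma$ be the charge density of the ionized dopants. At zero temperature, the potential energy $v$ of an electron is taken to solve
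\begin{equation}\label{eq:depletion}
\Div(\eM\nabla v)=4\pi\sigma\,\one_{\{-b<v<a\}},\qquad -b\leq v\leq a,
\end{equation}
where $\eM$ is the dielectric matrix. The crystal acts as a linear dielectric until a band edge reaches the Fermi level. At that point free carriers appear and cancel the charge of the dopants. Equation~\eqref{eq:depletion} is a double obstacle problem. It is known to be a singular limit of the nonlinear Poisson-Boltzmann equation~\cite{CafFri,MRS}, which is itself a macroscopic model.

The problem addressed here is to derive this theory from a microscopic quantum model in which all the electrons of the crystal are present and interact through Coulomb forces. We use the reduced Hartree-Fock model of Catto, Le Bris and Lions~\cite{CLL}, in the form developed for defects by Canc\`es, Deleurence and Lewin~\cite{CDL}.

\medskip

The macroscopic limits known for this model concern linear electrostatics. Canc\`es and Lewin~\cite{CanLew} obtained the Poisson equation with the matrix $\eM$ for a defect $\eta^3\sigma(\eta x)$, $\eta\to0$, whose potential is of order $\eta$. The derivation of Pekar's polaron by Lewin and Rougerie~\cite{LewRou-b} takes place in the same regime. At positive temperature, Chenn and Sigal~\cite{CheSig} derived the linearized Poisson-Boltzmann equation and Levitt~\cite{Lev} proved the screening of small defects. There are also results on a semiclassical regime~\cite{CMWZ}, and on slowly deformed Kohn-Sham crystals under gap and stability assumptions~\cite{ELu}. For random impurities, the closest work is that of Lahbabi~\cite{Lah}, based on~\cite{CaLaLe}. She expanded the density of states at low concentration, for impurities of small amplitude and a Yukawa interaction, and she raised the question of the Coulomb case.

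A junction is not a small perturbation. Its potential is of order one, the gap of the mean-field Hamiltonian may close, each dopant is a strong local defect, and the total charge of the dopants diverges. To our knowledge, neither~\eqref{eq:depletion} nor its version with discrete dopants has been derived before from a self-consistent quantum model of the crystal.

We prove that, when the densities $n_\alpha$ of the various species of dopants are small, the microscopic ground state energy is given to leading order by
\begin{equation}\label{eq:macro-intro}
\max_{-b\leq v\leq a}\left\{\sum_\alpha\int_{\R^3}n_\alpha\,g_\alpha(v)-\frac1{8\pi}\int_{\R^3}\nabla v\cdot\eM\nabla v\right\},
\end{equation}
and that the maximizer is the macroscopic potential. The microscopic model determines all three ingredients:
\begin{itemize}
\item $g_\alpha(u)$ is the energy of one isolated dopant when the bands are shifted by the constant $u$;
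\item $\eM$ accounts for the polarization of the Fermi sea between the dopants;
\item the constraint on $v$ accounts for the free electrons and holes.
\end{itemize}
No relation between the concentration and the size of the sample is assumed. The result therefore covers junctions as well as bulk doping.

\medskip

Our starting point is the method by which Lewin and Rougerie~\cite{LewRou} proved that the energies of two distant charges in the crystal decouple. They localize the Fermi sea $P$ with the operators
\begin{equation}\label{eq:X-intro}
X=P\chi P+(1-P)\chi(1-P),
\end{equation}
whose use goes back to~\cite{HLS,CDL}, and they observe that states localized in this way can be added without violating the Pauli principle. We cut and glue $N$ pieces in the same manner, with errors proportional to $N$.

The new difficulty is that the pieces do not decouple. Each one feels a potential of order one created by all the others. We handle this by applying the operation~\eqref{eq:X-intro} to the macroscopic potential itself. Its block-diagonal part is large, but it commutes with $P$ and only shifts the local Fermi level. Its off-diagonal part is small and is removed by a unitary rotation, as in the theory of almost invariant subspaces~\cite{Nen,Teu}. The energy of this rotation produces $\eM$. The argument is variational and never requires a gap for the Hamiltonian of the doped crystal.

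The temperature is zero, the nuclei are fixed and there is no exchange term. We obtain no rate of convergence. Concerning the question in~\cite{Lah}, we treat the energy and the potential at first order, not the density of states.

\section{Statement of the main results}

\subsection{The host crystal}

The nuclei of the pure crystal have a smooth $\Z^3$-periodic density, and $\Gamma=[-1/2,1/2)^3$ is the unit cell. The periodic reduced Hartree-Fock equations provide a smooth real periodic potential $V_{\rm per}$ and a Fermi level $\epsilon_{\rm F}$, see~\cite{CLL,CDL}. We set
$$H=-\tfrac12\Delta+V_{\rm per}-\epsilon_{\rm F},\qquad P=P^-=\one_{(-\infty,0)}(H),\qquad P^+=1-P.$$

\begin{assumption}[Insulating host]
There are $a,b>0$ such that $-a$ and $b$ belong to the spectrum of $H$ and $(-a,b)$ does not meet it. We write $I=[-b,a]$.
\end{assumption}

For an operator $B$ and $s,s'\in\{+,-\}$, let $B^{ss'}=P^sBP^{s'}$ and
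$$B^\dg=B^{++}+B^{--},\qquad B^\od=B^{+-}+B^{-+}=[[B,P],P].$$
We denote by $\gS^p$ the Schatten classes and by $\dot H^1$ the space of real $V\in L^6(\R^3)$ with $\nabla V\in L^2$. Its dual is the Coulomb space $\cC$, with scalar product $D(f,g)=\iint f(x)g(y)|x-y|^{-1}dx\,dy$. The duality pairing is written as an integral.

Let $\cQ$ be the Banach space of self-adjoint operators $Q$ with $|H|^{1/2}Q\in\gS^2$ and $|H|^{1/2}Q^\dg|H|^{1/2}\in\gS^1$. It carries the continuous linear forms
$$\cT(Q)=\Tr\big(|H|^{1/2}(Q^{++}-Q^{--})|H|^{1/2}\big),\qquad \Tr_0Q=\Tr Q^\dg.$$
The admissible perturbations of the Fermi sea form the convex set
$$\cK=\{Q\in\cQ:\ -P\leq Q\leq1-P\}.$$
We use the following three facts from~\cite[Section 3]{CDL}.

\smallskip\noindent(F1) There is a continuous linear map $Q\in\cQ\mapsto\rho_Q\in L^2\cap\cC$, which gives the usual density when $Q\in\gS^1$. For bounded $V\in\dot H^1$,
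$$\int V\rho_Q=\Tr(VQ^\dg)+\Tr(V^\od Q).$$

\smallskip\noindent(F2) The constraint in $\cK$ is equivalent to $Q^2\leq Q^{++}-Q^{--}$. Hence, on $\cK$,
$$\|Q^\dg\|_{\gS^1}+\norm{Q}_{\gS^2}^2\leq C\,\cT(Q),\qquad\norm{\rho_Q}_\cC\leq C(1+\cT(Q)).$$

\smallskip\noindent(F3) For $\nu\in L^1\cap L^2$ and $-b<u<a$, the functional $\cT(Q)+u\Tr_0Q+\frac12\norm{\rho_Q-\nu}_\cC^2$ has a minimizer in $\cK$, and all minimizers have the same density.

\smallskip
When the nuclear density is changed by $\nu$, the ground state energy and the mean-field potential, relative to the pure crystal, are
\begin{equation}\label{eq:E}
\boxed{E(\nu)=\min_{Q\in\cK}\Big\{\cT(Q)+\tfrac12\norm{\rho_Q-\nu}_\cC^2\Big\},\qquad V_\nu=(\rho_Q-\nu)*|x|^{-1},}
\end{equation}
where $Q$ is a minimizer in the second formula.

To define the dielectric matrix, let
$$\cL A=|H|A+A|H|,\qquad \cL^{-1}B=\int_0^\infty e^{-t|H|}Be^{-t|H|}\,dt,$$
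and let $\uTr$ be the trace per unit cell. The symmetric matrix $\eM\geq1$ is given by
\begin{equation}\label{eq:eM}
\xi\cdot\eM\xi=\min_{\substack{\Phi=\xi\cdot x+w\\ w\in H^1_{\rm per}(\Gamma)}}\left\{\int_\Gamma|\nabla\Phi|^2+4\pi\,\uTr\big(\Phi^\od\cL^{-1}\Phi^\od\big)\right\}.
\end{equation}
This is the Adler-Wiser formula of~\cite{CanLew}, written as a minimum. Only~\eqref{eq:eM} is used below. The microscopic and macroscopic field energies are
$$\Fo(V)=\frac1{8\pi}\int_{\R^3}|\nabla V|^2,\qquad\FM(v)=\frac1{8\pi}\int_{\R^3}\nabla v\cdot\eM\nabla v.$$

\subsection{The doped crystal}

We fix finitely many species of dopants. Each is described by a bounded real function $\nu_\alpha$ of compact support, with no condition on its sign or size. Let $z_\alpha=\int\nu_\alpha$ and
\begin{equation}\label{eq:g}
g_\alpha(u)=\inf_{Q\in\cK}\Big\{\cT(Q)+u(\Tr_0Q-z_\alpha)+\tfrac12\norm{\rho_Q-\nu_\alpha}_\cC^2\Big\}.
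\end{equation}
This function is concave and continuous on $I$ (Lemma~\ref{lem:g}).

A \emph{doping profile} is a family $n=(n_\alpha)$ of bounded non-negative functions of compact support. We associate with it the macroscopic problem
\begin{equation}\label{eq:M}
\boxed{\cM(n)=\max_{\substack{v\in\dot H^1\\-b\leq v\leq a}}J_n(v),\qquad J_n(v)=\sum_\alpha\int_{\R^3}n_\alpha\,g_\alpha(v)-\FM(v).}
\end{equation}
By the direct method and strict concavity, there is a unique maximizer $v_n$. Comparison with $v=0$ gives
\begin{equation}\label{eq:apriori}
|\cM(n)|+\FM(v_n)\leq C\sum_\alpha\int n_\alpha.
\end{equation}
Formally, $v_n$ solves the semiconductor equation
$$-\Div(\eM\nabla v)=4\pi\Big(\sum_\alpha n_\alpha\,g_\alpha'(v)+n_{\rm e}-n_{\rm h}\Big).$$
Here $g'_\alpha(v)$ is the excess number of electrons on a dopant. The Lagrange multipliers $n_{\rm e},n_{\rm h}\geq0$, carried by $\{v=-b\}$ and $\{v=a\}$, are the densities of free electrons and holes.

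If $\sum_\alpha n_\alpha\leq1$, we dope the crystal at random as follows. Each site $k\in\Z^3$ independently receives at most one dopant, of species $\alpha$ with probability $p_{k\alpha}=\int_{\Gamma+k}n_\alpha$. With $b_{k\alpha}$ the indicator of this event, the defect is
\begin{equation}\label{eq:random}
\nu=\sum_{k,\alpha}b_{k\alpha}\,\nu_\alpha(\cdot-k).
\end{equation}
The microscopic field has a peak at every dopant, so it has to be averaged before it is compared with $\nabla v_n$. We use for this the projection $\Pi_r$ onto Fourier modes of modulus at most $1/r$.

\begin{theorem}[Derivation of the semiconductor equation]\label{thm:main}
For every $\delta>0$ there are $p_0,N_0,r>0$ with the following property. If $n$ is a doping profile with $\sum_\alpha n_\alpha\leq p_0$ and $N:=\sum_\alpha\int n_\alpha\geq N_0$, then the random defect~\eqref{eq:random} satisfies
$$\EE\,\big|E(\nu)-\cM(n)\big|+\EE\norm{\Pi_r\nabla(V_\nu-v_n)}_{L^2}^2\leq\delta N.$$
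\end{theorem}

This is deduced from a deterministic statement. Fix a radial probability density $\theta\in C_c^\infty(B(0,1/2))$ and let $\theta_\ell=\ell^{-3}\theta(\cdot/\ell)$.

\begin{theorem}[Separated dopants]\label{thm:sep}
For every $\delta>0$ there are $\ell_0,r>0$ with the following property. Let $\ell\geq\ell_0$, let $y_1,\dots,y_N\in\Z^3$ be any number of sites at mutual distances at least $\ell$, and let $\alpha_1,\dots,\alpha_N$ be any species. Then
$$\nu=\sum_j\nu_{\alpha_j}(\cdot-y_j)\qquad\text{and}\qquad n_\alpha=\sum_{j:\ \alpha_j=\alpha}\theta_\ell(\cdot-y_j)$$
satisfy
$$\big|E(\nu)-\cM(n)\big|+\norm{\Pi_r\nabla(V_\nu-v_n)}_{L^2}^2\leq\delta N.$$
\end{theorem}

The two terms of $J_n$ are comparable when the size of the doped region is the inverse square root of the concentration. This is the regime of junctions.

\begin{corollary}[Junctions]\label{cor:junction}
Fix a doping profile $n$ and dope the crystal according to $\eta^2n(\eta\,\cdot)$. As $\eta\to0$, we have for every ball $B$
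$$\EE\,\big|\eta E(\nu)-\cM(n)\big|\to0,\qquad\EE\norm{V_\nu(\cdot/\eta)-v_n}_{L^2(B)}^2\to0.$$
\end{corollary}

If the charge of the dopants is smeared out, the functions $g_\alpha$ disappear from the limit.

\begin{corollary}[Depletion approximation]\label{cor:depletion}
Let $\sigma$ be a bounded real function of compact support and $\sigma_\eta=\eta^2\sigma(\eta\,\cdot)$. Then
$$\lim_{\eta\to0}\eta E(\sigma_\eta)=\max_{\substack{v\in\dot H^1\\-b\leq v\leq a}}\Big\{-\int\sigma v-\FM(v)\Big\},$$
and $V_{\sigma_\eta}(\cdot/\eta)$ converges in $L^2_{\rm loc}$ to the maximizer.
\end{corollary}

The last problem is the variational form of~\eqref{eq:depletion}. In much larger samples the field energy becomes negligible and the crystal is locally neutral.

\begin{corollary}[Bulk doping]\label{cor:bulk}
Fix $c_\alpha\geq0$ and dope the crystal according to $n_\alpha=p\,c_\alpha\one_{L\Gamma}$. Then
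$$\lim_{p\to0}\ \limsup_{L\to\infty}\ \EE\left|\frac{E(\nu)}{pL^3}-\max_{u\in I}\sum_\alpha c_\alpha g_\alpha(u)\right|=0.$$
\end{corollary}

Section~\ref{sec:prop} collects the properties of the crystal that we need. Theorem~\ref{thm:sep} is proved in Section~\ref{sec:sep}, and Theorem~\ref{thm:main} and its corollaries in Section~\ref{sec:random}. The linear response computation is left to the Appendix.

\section{Properties of the crystal}\label{sec:prop}

The constants $C,c>0$ never depend on the number or the positions of the dopants. As recalled in the Appendix, the gap implies $|P(x,y)|\leq Ce^{-c|x-y|}$. Since $\norm{f(\cdot+h)-f}_{L^2}\leq|h|\norm{\nabla f}_{L^2}$, we have
\begin{equation}\label{eq:diff}
\iint|f(x)-f(y)|^2e^{-c|x-y|}\,dx\,dy\leq C\norm{\nabla f}_{L^2}^2.
\end{equation}
An operator with $|B(x,y)|\leq\beta e^{-c|x-y|}$ therefore satisfies
\begin{equation}\label{eq:kernel}
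\norm{B}\leq C\beta,\qquad\norm{Bf}_{\gS^2}\leq C\beta\norm{f}_{L^2},\qquad\norm{[f,B]}_{\gS^2}\leq C\beta\norm{\nabla f}_{L^2}.
\end{equation}
In particular,
\begin{equation}\label{eq:offdiag}
\norm{f^\od}_{\gS^2}\leq C\norm{\nabla f}_{L^2},\qquad|f^\od(x,y)|\leq C\norm{\nabla f}_{L^\infty}e^{-c|x-y|}.
\end{equation}

\subsection{Continuity and sums of neutral charges}

\begin{lemma}[Dependence on the defect]\label{lem:lip}
For $\nu,\nu'\in L^1\cap L^2$,
$$\big|E(\nu)^{1/2}-E(\nu')^{1/2}\big|\leq\norm{\nu-\nu'}_\cC,\qquad\norm{\nabla(V_\nu-V_{\nu'})}_{L^2}^2\leq4\pi\norm{\nu-\nu'}_\cC^2.$$
\end{lemma}

\begin{proof}
For each $Q$, the square root of the energy in~\eqref{eq:E} is $1$-Lipschitz in $\nu$. This gives the first bound. Let $Q,Q'$ be minimizers, $s=\rho_Q-\nu$ and $s'=\rho_{Q'}-\nu'$. Minimality of $Q$ on the convex set $\cK$ gives $\cT(Q'-Q)+D(s,\rho_{Q'}-\rho_Q)\geq0$. Adding the symmetric inequality yields $\norm{s-s'}_\cC^2\leq D(s-s',\nu'-\nu)$, hence the second bound.
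\end{proof}

\begin{lemma}[Neutral charges]\label{lem:neutral}
Let $y_1,\dots,y_N$ be at mutual distances at least $\ell$, and assume that $\int h_j=0$ for all $j$. Then
$$\Big\|\sum_jh_j\Big\|_\cC^2\leq C\ell^2\sum_j\int|h_j(x)|^2e^{|x-y_j|/\ell}\,dx.$$
\end{lemma}

\begin{proof}
By scaling we may take $\ell=1$. Let $V\in C_c^\infty$ and let $V_j$ be its average with the weight $e^{-|x-y_j|}$. Then $\int Vh_j=\int(V-V_j)h_j$. By Jensen's inequality,
\begin{multline*}
\sum_j\int|V-V_j|^2e^{-|x-y_j|}\,dx\\
\leq C\iint|V(x)-V(y)|^2\sum_je^{-|x-y_j|-|y-y_j|}\,dx\,dy.
\end{multline*}
The last sum is at most $Ce^{-|x-y|/2}$. We conclude by~\eqref{eq:diff}, the Cauchy-Schwarz inequality and duality.
\end{proof}

\subsection{Gluing and cutting}

Fix a smooth function $0\leq\chi\leq1$, equal to $1$ on $B(0,1)$ and to $0$ outside $B(0,2)$, such that $\sqrt{1-\chi^2}$ is smooth. Let $y_1,\dots,y_N\in\Z^3$ be at mutual distances at least $\ell\geq4R\geq4$, and put
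$$\chi_j=\chi\big((\cdot-y_j)/R\big),\qquad X_j=\chi_j^\dg=P\chi_jP+P^+\chi_jP^+.$$
The next lemma is the gluing lemma of~\cite[Section 3.2]{LewRou}, with $N$ pieces instead of two.

\begin{lemma}[Gluing]\label{lem:glue}
If $-P\leq Q_j\leq P^+$ for all $j$, then $-P\leq\sum_jX_jQ_jX_j\leq P^+$.
\end{lemma}

\begin{proof}
We have $\sum_jX_jP^\pm X_j=\sum_jP^\pm\chi_jP^\pm\chi_jP^\pm\leq P^\pm\big(\sum_j\chi_j^2\big)P^\pm\leq P^\pm$.
\end{proof}

For the converse operation we need errors that are uniform in $N$, in the presence of a potential which may close the gap.

\begin{lemma}[Cutting]\label{lem:cut}
Let $Q\in\cK$ and $Q_j=X_jQX_j$. Then $Q_j\in\cK$ and $\sum_j\cT(Q_j)\leq C\,\cT(Q)$. Moreover:

\noindent{\rm(i)} If $v:\R^3\to I$ is Lipschitz, then
\begin{multline*}
\cT(Q)+\Tr(vQ^\dg)\geq\sum_j\big(\cT(Q_j)+v(y_j)\Tr_0Q_j\big)\\
-C\big(R^{-2}+R\norm{\nabla v}_{L^\infty}\big)\cT(Q).
\end{multline*}
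{\rm(ii)} Let $\cW\subset C_c^\infty$ be finite and let $W_j(\cdot+y_j)\in\cW$. If $R$ is large enough, depending on $\cW$, then
$$\Big|\sum_j\int W_j(\rho_Q-\rho_{Q_j})\Big|\leq C_\cW\frac{\sqrt N}R\norm{Q}_{\gS^2}.$$
\end{lemma}

\begin{proof}
Let $\chi_0=(1-\sum_{j\geq1}\chi_j^2)^{1/2}$ and $X_0=\chi_0^\dg$. Fix a sign $s$ and $\psi\in H^1\cap\operatorname{Ran}P^s$. For $j\geq0$ we have $\chi_j\psi=X_j\psi+r_j$, where $r_j=P^{-s}\chi_j\psi=\pm[P,\chi_j]\psi$. We claim that
\begin{equation}\label{eq:rj}
\sum_{j\geq0}\big(\norm{r_j}^2+\norm{Hr_j}^2\big)\leq CR^{-2}\norm{\psi}^2.
\end{equation}
Since $\sum_j|\chi_j(x)-\chi_j(y)|^2\leq CR^{-2}|x-y|^2$, the bound on $\sum\norm{r_j}^2$ follows from the decay of $P(x,y)$ and the Minkowski and Young inequalities. If $s=+$, the rest of~\eqref{eq:rj} holds because $HP$ is bounded. If $s=-$, we write
$$Hr_j=P^+[H,\chi_j]\psi+P^+\chi_jH\psi.$$
The first term contributes at most $CR^{-2}\norm{\psi}_{H^1}^2\leq CR^{-2}\norm{\psi}^2$. The second is $r_j$ with $\psi$ replaced by $H\psi\in\operatorname{Ran}P$. This proves~\eqref{eq:rj}.

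Put $u_j=v(y_j)$ for $j\geq1$. Put $u_0=-b$ if $s=+$ and $u_0=a$ if $s=-$, so that $sv\geq su_0$ everywhere. The IMS formula gives
$$s\langle\psi,(H+v)\psi\rangle\geq\sum_{j\geq0}s\langle\chi_j\psi,(H+u_j)\chi_j\psi\rangle-C\big(R^{-2}+R\norm{\nabla v}_{L^\infty}\big)\norm{\psi}^2.$$
As $H+u_j$ commutes with $P$, the bound~\eqref{eq:rj} allows us to replace $\chi_j\psi$ by $X_j\psi$. All the terms in the sum are then non-negative, because $u_j\in I$, and we drop the one with $j=0$. Summing over the eigenfunctions of $sQ^{ss}\geq0$ and over $s$, and using (F2), we get (i). The case $v=0$ gives $\sum_j\cT(Q_j)\leq C\,\cT(Q)$. Hence $Q_j\in\cK$, by Lemma~\ref{lem:glue} and (F2).

For (ii), take $R$ so large that $\chi_jW_j=W_j$. Since $X_j=\chi_j-\chi_j^\od$,
$$B_j:=X_jW_jX_j-W_j=-\chi_j^\od W_j-W_j\chi_j^\od+\chi_j^\od W_j\chi_j^\od.$$
By~\eqref{eq:offdiag}, $|B_j(x,y)|\leq C_\cW R^{-1}e^{-c|x-y_j|-c|y-y_j|}$, and so $\|\sum_jB_j\|_{\gS^2}\leq C_\cW\sqrt N/R$. Finally, $X_j$ commutes with $P$, so (F1) gives $\int W_j(\rho_{Q_j}-\rho_Q)=\Tr(B_jQ)$.
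\end{proof}

\subsection{A single dopant}

In this subsection the species is fixed and we omit the index $\alpha$. We denote by $[u]_I$ the point of $I$ closest to $u\in\R$.

\begin{lemma}[The function $g$]\label{lem:g}
On $I$, the function $g$ is concave and continuous, and $0\leq g(u)+zu\leq\frac12\norm{\nu}_\cC^2$. Outside $I$ it equals $-\infty$.
\end{lemma}

\begin{proof}
For $u\in I$ we have $\cT(Q)+u\Tr_0Q\geq0$ on $\cK$. This gives the lower bound, and $Q=0$ gives the upper bound. As an infimum of affine functions, $g$ is concave and upper semi-continuous. Being finite on $I$, it is continuous there.

If $u<-b$, there is a normalized $f\in H^2\cap\operatorname{Ran}P^+$ with $\langle f,(H+u)f\rangle=-\kappa<0$. Given $K>0$ and $m\geq2K$, choose lattice translates $f_1,\dots,f_m$ of $f$ so far apart that their Gram matrix is at most $2$ and $D(|f_i|^2,|f_j|^2)\leq1/m$ for $i\neq j$. Then $Q=\frac Km\sum_i|f_i\rangle\langle f_i|$ belongs to $\cK$, with $\cT(Q)+u\Tr_0Q=-K\kappa$ and $\norm{\rho_Q}_\cC^2\leq CK^2/m$. Letting $m\to\infty$ and then $K\to\infty$ gives $g(u)=-\infty$. For $u>a$ we take $f\in\operatorname{Ran}P$ and reverse the sign of $Q$.
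\end{proof}

The next two lemmas approximate $g$ from above and from below by finitely many localized objects. The first one also takes care of the free carriers.

\begin{lemma}[Trial states]\label{lem:states}
For every $\delta>0$ and all large enough $R$, there are finitely many $Q_\iota\in\cK$ with the following properties. Let $X=\chi(\cdot/R)^\dg$, $\widetilde Q_\iota=XQ_\iota X$ and
$$s_\iota=\rho_{\widetilde Q_\iota}-\nu,\qquad q_\iota=\int s_\iota,\qquad e_\iota=\cT(\widetilde Q_\iota)+\tfrac12\norm{s_\iota}_\cC^2.$$
Then $\widetilde Q_\iota$ is trace-class, $s_\iota\in L^2$ decays exponentially at infinity, the $q_\iota$ take both signs, and
\begin{equation}\label{eq:gtilde}
\widetilde g(u):=\min_\iota(e_\iota+q_\iota u)\leq g([u]_I)+\delta\qquad\text{for all }u\in\R.
\end{equation}
\end{lemma}

\begin{proof}
Each $Q\in\cK$ defines an affine function of $u$ in~\eqref{eq:g}, which is non-negative at $u=0$. By compactness of $I$ and continuity of $g$, finitely many of these functions have a minimum smaller than $g([u]_I)+\delta/2$ on $[-b-\beta,a+\beta]$, for some $\beta>0$. Since $g(a+\beta)=-\infty$, another one is smaller than $\min(0,g(a))$ at $a+\beta$. Its slope is negative, so it stays below $g(a)$ to the right of that point. We argue in the same way at $-b-\beta$.

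By~\cite[Section 3.2]{LewRou}, $XQX\to Q$ in $\cQ$ as $R\to\infty$, for every $Q\in\cQ$. Hence~\eqref{eq:gtilde} holds for large $R$, with $q_\iota=\Tr_0\widetilde Q_\iota-z$.

Write $\chi_R=\chi(\cdot/R)$, so that $XQX=\sum_{s,s'}P^s\chi_RQ^{ss'}\chi_RP^{s'}$. This operator is trace-class because $Q^\dg\in\gS^1$ and $Q,P\chi_R\in\gS^2$. In particular $q_\iota=\int s_\iota$. Outside $B(0,2R)$ the functions $P^+\chi_Rf$ and $-P\chi_Rf$ coincide, so the density is bounded there by $C\int_{B(0,2R)}|P(x,y)|^2dy$.
\end{proof}

\begin{lemma}[Trial potentials]\label{lem:potentials}
For every $\delta>0$ there is a finite set $\cW\subset C_c^\infty$ with the following property. For each $u\in I$, some $W\in\cW$ satisfies
$$\cT(Q)+u(\Tr_0Q-z)+\int W(\rho_Q-\nu)-\Fo(W)\geq g(u)-\delta\big(1+\cT(Q)\big)$$
for all $Q\in\cK$.
\end{lemma}

\begin{proof}
For $u$ in the interior of $I$, let $Q_u$ be a minimizer given by (F3) and let $W_u=(\rho_{Q_u}-\nu)*|x|^{-1}$. With $W=W_u$, the left side is minimal at $Q=Q_u$, by the first-order condition, and its value there is $g(u)$. By (F2), changing $u$ slightly, and $W$ slightly in $\dot H^1$, changes the left side by at most $\frac\delta2(1+\cT(Q))$. We use a fine finite net of interior points, the uniform continuity of $g$, and the density of $C_c^\infty$ in $\dot H^1$.
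\end{proof}

\subsection{Polarizing the Fermi sea}\label{sec:pol}

We call $v$ a \emph{slow potential} if
\begin{equation}\label{eq:slow}
v=\theta_\ell*v_0,\qquad v_0\in\dot H^1,\qquad\norm{v_0}_{L^\infty}\leq M,\qquad\norm{\nabla v_0}_{L^2}\leq M\sqrt N,
\end{equation}
with $\ell\geq1$. In this subsection constants may depend on $M$, but not on $\ell$ or $N$. We have
$$\ell\norm{\nabla v}_{L^\infty}+\ell^2\norm{\nabla^2v}_{L^\infty}\leq C,\qquad\norm{\nabla v}_{L^2}+\ell\norm{\nabla^2v}_{L^2}\leq C\sqrt N.$$
Let $w_i$ be the minimizer of mean zero in~\eqref{eq:eM} when $\xi$ is the $i$th basis vector, and set
$$v^\sharp=v+\sum_{i=1}^3w_i\,\partial_iv.$$
The following lemma is proved in the Appendix.

\begin{lemma}[Linear response]\label{lem:response}
The functions $w_i$ are Lipschitz. For every slow potential $v$ there is $A=A^\od\in\cQ$ such that
\begin{gather}
|A(x,y)|\leq C\ell^{-1}e^{-c|x-y|},\qquad\norm{HA}_{\gS^2}\leq C\sqrt N,\label{eq:A1}\\
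\big\|\cL A+(v^\sharp)^\od\big\|_{\gS^2}\leq C\sqrt N/\ell,\label{eq:A2}\\
\big\|4\pi\rho_A+\Delta v^\sharp-\Div(\eM\nabla v)\big\|_\cC\leq C\sqrt N/\ell.\label{eq:A3}
\end{gather}
\end{lemma}

The regularity of the $w_i$ implies
\begin{equation}\label{eq:sharp}
\|v^\sharp-v\|_{L^\infty}+\|\nabla v^\sharp\|_{L^\infty}\leq\frac C\ell,\qquad\|v^\sharp-v\|_{L^2}+\|\nabla v^\sharp\|_{L^2}\leq C\sqrt N.
\end{equation}
Integrating by parts, we also get
\begin{equation}\label{eq:cross}
\frac1{8\pi}\int\nabla v^\sharp\cdot\eM\nabla v=\FM(v)+O(N/\ell).
\end{equation}
The operator $S=[A,P]=A^{+-}-A^{-+}$ is skew-adjoint and obeys the bounds~\eqref{eq:A1}. A computation on each block gives $[S,P]=A$ and $[H,S]=\cL A$. We use $S$ to polarize an arbitrary state:
$$Q^S=e^S(P+Q)e^{-S}-P.$$

\begin{lemma}[Polarizing a state]\label{lem:rotate}
The map $Q\mapsto Q^S$ is a bijection of $\cK$. If $Q$ or $Q^S$ has Hilbert-Schmidt norm at most $M\sqrt N$, then both have norm at most $C\sqrt N$, and
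\begin{gather}
\Big\|\rho_{Q^S}-\rho_Q-\frac{\Div(\eM\nabla v)-\Delta v^\sharp}{4\pi}\Big\|_\cC\leq\frac{C\sqrt N}\ell,\label{eq:rot-rho}\\
\cT(Q^S)=\cT(Q)-\Tr\big((v^\sharp)^\od Q\big)+\FM(v)-\Fo(v^\sharp)+O(N/\ell).\label{eq:rot-T}
\end{gather}
\end{lemma}

\begin{proof}
The operator $Q_t=Q^{tS}$ solves $\dot Q_t=A+[S,Q_t]$. The map $B\mapsto[S,B]$ is bounded on $\cQ$, since $|H|^{1/2}SB|H|^{1/2}$ is a product of two Hilbert-Schmidt operators. Thus $t\mapsto Q_t$ is $C^1$ in $\cQ$. The constraint $0\leq P+Q_t\leq1$ is preserved, and the inverse map is obtained from $-S$.

Duhamel's formula gives $\big|\norm{Q_t}_{\gS^2}-\norm{Q}_{\gS^2}\big|\leq\norm{A}_{\gS^2}\leq C\sqrt N$ for $0\leq t\leq1$. As $\norm S\leq C/\ell$, the equation then yields
\begin{equation}\label{eq:Qt}
\norm{Q_t-Q-tA}_{\gS^2}\leq C\sqrt N/\ell.
\end{equation}
For $V\in C_c^\infty$, by~\eqref{eq:kernel},
$$\Big|\int V(\rho_{Q^S}-\rho_Q-\rho_A)\Big|=\Big|\int_0^1\Tr\big([V,S]Q_t\big)\,dt\Big|\leq\frac{C\sqrt N}\ell\norm{\nabla V}_{L^2}.$$
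Together with~\eqref{eq:A3}, this is~\eqref{eq:rot-rho}.

Next, $\cT(A)=0$. Since $HS\in\gS^2$, cyclicity of the trace gives $\cT([S,Q_t])=\Tr([H,S]Q_t)=\Tr((\cL A)Q_t)$. Using~\eqref{eq:Qt} and~\eqref{eq:A2}, we obtain
$$\cT(Q^S)-\cT(Q)=-\Tr\big((v^\sharp)^\od(Q+\tfrac12A)\big)+O(N/\ell).$$
Finally $\frac12\Tr((v^\sharp)^\od A)=\frac12\int v^\sharp\rho_A=\Fo(v^\sharp)-\FM(v)+O(N/\ell)$, by~\eqref{eq:A3} and~\eqref{eq:cross}.
\end{proof}

\section{Separated dopants: Proof of Theorem~\ref{thm:sep}}\label{sec:sep}

Fix $0<\delta\leq1$. We write $\theta_j=\theta_\ell(\cdot-y_j)$, $\nu_j=\nu_{\alpha_j}(\cdot-y_j)$, $g_j=g_{\alpha_j}$ and $z_j=z_{\alpha_j}$. The $\theta_j$ have disjoint supports. Constants in $C_\delta$ and $O_\delta$ may depend on $\delta$, whereas $C$ does not. We always take $\ell$ large, depending on $\delta$.

\subsubsection*{Step 1. Choice of the charge states}
Apply Lemma~\ref{lem:states} to each species, with a common radius $R$. We add an index $j$ to the resulting objects for the species $\alpha_j$, translated to $y_j$.

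Consider measurable weights $t_{j\iota}(x)\geq0$ on the support of $\theta_j$, with $\sum_\iota t_{j\iota}=1$. Define
$$\sigma_j=\theta_j\sum_\iota t_{j\iota}q_{j\iota},\qquad\sigma=\sum_j\sigma_j,$$
and let $v_0\in\dot H^1$ solve $-\Div(\eM\nabla v_0)=4\pi\sigma$. The functional
$$\Psi(t)=\sum_{j,\iota}e_{j\iota}\int\theta_jt_{j\iota}+\FM(v_0)$$
is convex and continuous on a weakly compact convex subset of $L^2$. We choose $t$ to be a minimizer. Its first-order condition says that, for almost every $x$, the weights $t_{j\iota}(x)$ are carried by the indices $\iota$ that minimize $e_{j\iota}+q_{j\iota}v_0(x)$. Since $\int\sigma v_0=2\FM(v_0)$, we deduce from~\eqref{eq:gtilde} that
\begin{equation}\label{eq:Psi}
\Psi(t)=\sum_j\int\theta_j\,\widetilde g_j(v_0)-\FM(v_0)\leq J_n([v_0]_I)+\delta N\leq\cM(n)+\delta N.
\end{equation}
As $e_{j\iota}\geq0$, this implies $\FM(v_0)\leq CN$.

The slopes $q_{j\iota}$ take both signs. There is therefore $M$, depending on $\delta$, such that the minimizing indices have $q_{j\iota}<0$ where $v_0>M$ and $q_{j\iota}>0$ where $v_0<-M$. Testing the equation against $(\pm v_0-M)_+$ gives $|v_0|\leq M$. Hence $v=\theta_\ell*v_0$ is a slow potential, and
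\begin{equation}\label{eq:v-upper}
-\Div(\eM\nabla v)=4\pi\,\theta_\ell*\sigma,\qquad\FM(v)\leq\FM(v_0).
\end{equation}

\subsubsection*{Step 2. Upper bound}
Let $\bar t_{j\iota}=\int\theta_jt_{j\iota}$ and
$$Q=\sum_jX_j\Big(\sum_\iota\bar t_{j\iota}Q_{j\iota}\Big)X_j,\qquad s_j=\sum_\iota\bar t_{j\iota}s_{j\iota}.$$
By Lemma~\ref{lem:glue}, $Q\in\cK$. We have $\norm{Q}_{\gS^1}+\norm{Q}_{\gS^2}^2\leq C_\delta N$, $\rho_Q-\nu=\sum_js_j$ and $\int s_j=\int\sigma_j$. By convexity,
\begin{equation}\label{eq:sum-e}
\cT(Q)+\frac12\sum_j\norm{s_j}_\cC^2\leq\sum_{j,\iota}\bar t_{j\iota}e_{j\iota}=\Psi(t)-\FM(v_0).
\end{equation}
Our trial state is $Q^S$, with $S$ associated with $v$.

We first separate the short-range and long-range parts of the field of each dopant. Let $\zeta\in C_c^\infty(B(0,1/2))$ be equal to $1$ on $B(0,1/4)$, and set
$$\zeta_j=\zeta\big((\cdot-y_j)/\ell\big),\quad\phi_j=s_j*|x|^{-1},\quad W_j=\zeta_j\phi_j,\quad W=\sum_jW_j.$$
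For $|x-y_j|\geq C_\delta$ we have $|\phi_j|\leq C_\delta|x-y_j|^{-1}$ and $|\nabla\phi_j|\leq C_\delta|x-y_j|^{-2}$. Hence
\begin{align*}
h_j&:=s_j+\frac{\Delta W_j}{4\pi}-\theta_\ell*\sigma_j\\
&=(1-\zeta_j)s_j+\frac{2\nabla\zeta_j\cdot\nabla\phi_j+\phi_j\Delta\zeta_j}{4\pi}-\theta_\ell*\sigma_j
\end{align*}
has zero integral and satisfies $|h_j|\leq C_\delta\ell^{-3}e^{-|x-y_j|/\ell}$. Lemma~\ref{lem:neutral} gives $\|\sum_jh_j\|_\cC^2\leq C_\delta N/\ell$. Combining this with~\eqref{eq:rot-rho} and~\eqref{eq:v-upper}, we find
\begin{equation}\label{eq:trial-density}
\Big\|\rho_{Q^S}-\nu+\frac{\Delta(W+v^\sharp)}{4\pi}\Big\|_\cC\leq C_\delta\sqrt{N/\ell}.
\end{equation}

The $W_j$ have disjoint supports and $\Fo(W_j)\leq\frac12\norm{s_j}_\cC^2+C_\delta/\ell$. Moreover, $\nabla W_j$ has $L^1$ norm at most $C_\delta\sqrt\ell$ inside $B(y_j,\sqrt\ell)$, and $L^2$ norm at most $C_\delta\ell^{-1/4}$ outside this ball. By~\eqref{eq:sharp},
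$$\Big|\int\nabla W\cdot\nabla v^\sharp\Big|\leq C_\delta N\ell^{-1/4}.$$
Thus~\eqref{eq:trial-density} implies
$$\tfrac12\norm{\rho_{Q^S}-\nu}_\cC^2\leq\frac12\sum_j\norm{s_j}_\cC^2+\Fo(v^\sharp)+C_\delta N\ell^{-1/4}.$$
By~\eqref{eq:offdiag} and~\eqref{eq:sharp}, $|\Tr((v^\sharp)^\od Q)|\leq\|(v^\sharp)^\od\|\norm{Q}_{\gS^1}\leq C_\delta N/\ell$. So~\eqref{eq:rot-T} reads
$$\cT(Q^S)=\cT(Q)+\FM(v)-\Fo(v^\sharp)+O_\delta(N/\ell).$$
Adding the last two displays and using~\eqref{eq:Psi}--\eqref{eq:sum-e}, we conclude that
\begin{equation}\label{eq:upper}
E(\nu)\leq\cM(n)+\delta N+C_\delta N\ell^{-1/4}.
\end{equation}
The case $\delta=1$ shows that $E(\nu)\leq CN$ for large $\ell$.

\subsubsection*{Step 3. Lower bound}
We now take $v=\theta_\ell*v_n$. By~\eqref{eq:apriori} this is a slow potential, with $M$ independent of $\delta$, and its values lie in $I$. Let $u_j=v(y_j)=\int\theta_jv_n$. By Jensen's inequality,
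\begin{equation}\label{eq:jensen}
\sum_jg_j(u_j)\geq\sum_j\int\theta_j\,g_j(v_n)=\cM(n)+\FM(v_n).
\end{equation}
Let $W_j$ be the potential given by Lemma~\ref{lem:potentials} for the species $\alpha_j$ and the value $u_j$, translated to $y_j$. Put $W=\sum_jW_j$ and $V=v^\sharp+W$. The supports of the $W_j$ are disjoint, so
\begin{equation}\label{eq:W}
\norm{\nabla W}_{L^1}+\norm{W}_{H^1}^2\leq C_\delta N.
\end{equation}

By Lemma~\ref{lem:rotate}, a minimizer for $E(\nu)$ can be written as $Q^S$ with $Q\in\cK$. Since $\cT(Q^S)\leq E(\nu)\leq CN$, the same lemma, (F2) and~\eqref{eq:offdiag} give
\begin{equation}\label{eq:TQ}
\|Q^\dg\|_{\gS^1}+\norm{Q}_{\gS^2}^2+\cT(Q)\leq CN.
\end{equation}
Completing the square in the Coulomb energy, we have
\begin{equation}\label{eq:dual}
E(\nu)-\Fo(V_\nu-V)=\cT(Q^S)+\int V(\rho_{Q^S}-\nu)-\Fo(V).
\end{equation}
The first term on the right is given by~\eqref{eq:rot-T}. For the others, the estimates~\eqref{eq:sharp}--\eqref{eq:rot-rho} and~\eqref{eq:W} give
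\begin{align*}
\int V\rho_{Q^S}&=\int V\rho_Q+2\Fo(v^\sharp)-2\FM(v)+O_\delta(N/\ell),\\
\int V\nu&=\sum_j\Big(u_jz_j+\int W_j\nu_j\Big)+O(N/\ell),\\
\Fo(V)&=\Fo(v^\sharp)+\sum_j\Fo(W_j)+O_\delta(N/\ell).
\end{align*}
The off-diagonal part of $v^\sharp$ now cancels. Indeed, by (F1), \eqref{eq:sharp} and~\eqref{eq:TQ},
$$\int v^\sharp\rho_Q-\Tr\big((v^\sharp)^\od Q\big)=\Tr(v^\sharp Q^\dg)=\Tr(vQ^\dg)+O(N/\ell).$$
Up to $O_\delta(N/\ell)$, the right side of~\eqref{eq:dual} is therefore
$$\cT(Q)+\Tr(vQ^\dg)+\sum_j\Big(\int W_j(\rho_Q-\nu_j)-u_jz_j-\Fo(W_j)\Big)-\FM(v).$$
Lemma~\ref{lem:cut} with $R=\sqrt\ell$ bounds this from below by
$$\sum_j\Big(\cT(Q_j)+u_j(\Tr_0Q_j-z_j)+\int W_j(\rho_{Q_j}-\nu_j)-\Fo(W_j)\Big)-\FM(v)-\frac{C_\delta N}{\sqrt\ell},$$
where $Q_j\in\cK$ and $\sum_j\cT(Q_j)\leq CN$. By Lemma~\ref{lem:potentials} and translation invariance, the sum is at least $\sum_jg_j(u_j)-C\delta N$. With~\eqref{eq:jensen} we arrive at
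\begin{equation}\label{eq:lower}
E(\nu)\geq\cM(n)+\big(\FM(v_n)-\FM(v)\big)+\Fo(V_\nu-V)-C\delta N-\frac{C_\delta N}{\sqrt\ell}.
\end{equation}

\subsubsection*{Step 4. Conclusion}
The multiplier $\tau(k)=\int\theta(x)e^{-ik\cdot x}dx$ takes values in $[-1+c,1]$ for some $c>0$. Hence $(1-\tau)^2\leq C(1-\tau^2)$, and
$$\FM(v_n-v)\leq C\big(\FM(v_n)-\FM(v)\big).$$
For $\ell$ large, \eqref{eq:upper} and~\eqref{eq:lower} thus give
$$|E(\nu)-\cM(n)|+\norm{\nabla(v_n-v)}_{L^2}^2+\norm{\nabla(V_\nu-V)}_{L^2}^2\leq C\delta N.$$
Finally, $\norm{V-v}_{L^2}^2\leq C_\delta N$ by~\eqref{eq:sharp} and~\eqref{eq:W}. Therefore $\norm{\Pi_r\nabla(V-v)}_{L^2}^2\leq C_\delta N/r^2\leq\delta N$ for $r$ large, depending only on $\delta$. Since $\delta$ is arbitrary, the theorem follows.\qed

\section{Random doping: Proof of Theorem~\ref{thm:main}}\label{sec:random}

Random dopants can be close to each other. We will delete those that are, and restore the average charge by making the remaining ones slightly stronger.

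\subsubsection*{Step 1. Thinning}
Fix $0<\delta\leq1$, and choose Lipschitz functions $\widehat g_\alpha$ with $|\widehat g_\alpha-g_\alpha|\leq\delta$ on $I$. Let $\Lambda$ bound their Lipschitz constants. Denote by $g_\alpha^\lambda$ the function~\eqref{eq:g} for the dopant $\lambda\nu_\alpha$. As in Lemma~\ref{lem:lip}, $(g_\alpha^\lambda(u)+\lambda z_\alpha u)^{1/2}$ is Lipschitz in $\lambda$, uniformly in $u\in I$. We can thus fix $\lambda\in(1,1+\delta^2]$ such that
$$|g_\alpha^\lambda/\lambda-g_\alpha|\leq\delta\quad\text{on }I.$$
Let $\ell_0$ and $r$ be given by Theorem~\ref{thm:sep} for $\delta$ and the dopants $\lambda\nu_\alpha$. Fix $\ell\geq\ell_0$ with $\Lambda\ell^{-1/2}\leq\delta$. From now on $p_0$ is small, depending on these choices.

Let $i_k$ be the indicator of the event that no site other than $k$ is doped at distance less than $\ell$ from $k$. Then $\EE i_k\geq1-Cp_0\ell^3\geq1/\lambda$. Let $a_k$ be new independent Bernoulli variables with mean $1/(\lambda\EE i_k)$, and set
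$$b'_{k\alpha}=a_ki_kb_{k\alpha},\qquad\nu'=\sum_{k,\alpha}b'_{k\alpha}\lambda\nu_\alpha(\cdot-k),\qquad n'_\alpha=\sum_kb'_{k\alpha}\theta_\ell(\cdot-k).$$
Then $\EE b'_{k\alpha}=p_{k\alpha}/\lambda$, and the number $N'$ of retained dopants has mean $N/\lambda$. These dopants are $\ell$-separated. Let $J'$, $\cM'$ and $v'$ be the macroscopic functional, its maximum and its maximizer for the profile $n'$ and the functions $g_\alpha^\lambda$. Theorem~\ref{thm:sep} gives
\begin{equation}\label{eq:thin}
|E(\nu')-\cM'|+\norm{\Pi_r\nabla(V_{\nu'}-v')}_{L^2}^2\leq\delta N'.
\end{equation}
In particular $E(\nu')\leq CN'$.

\subsubsection*{Step 2. Comparison of the microscopic problems}
Fix $\alpha$ and consider the centered variables
$$Z_k=b_{k\alpha}-\lambda b'_{k\alpha},\qquad Y_k=\lambda b'_{k\alpha}-p_{k\alpha}.$$
We have $\EE Z_k^2=(\lambda-1)p_{k\alpha}$ and $\EE Y_k^2\leq2p_{k\alpha}$. For $k\neq l$, both $|\EE Z_kZ_l|$ and $|\EE Y_kY_l|$ are at most $4p_{k\alpha}p_{l\alpha}$, and they vanish when $|k-l|>2\ell$. Expanding the square, we get
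$$\EE\norm{\nu-\nu'}_\cC^2\leq C(\lambda-1+p_0\ell^3)N\leq C\delta^2N.$$
By Lemma~\ref{lem:lip} and the Cauchy-Schwarz inequality,
\begin{equation}\label{eq:micro-comp}
\EE|E(\nu)-E(\nu')|+\EE\norm{\nabla(V_\nu-V_{\nu'})}_{L^2}^2\leq C\delta N.
\end{equation}

\subsubsection*{Step 3. Comparison of the macroscopic problems}
We write
$$\lambda n'_\alpha-n_\alpha=\sum_kY_k\theta_\ell(\cdot-k)+\sum_kh_k,\qquad h_k=p_{k\alpha}\theta_\ell(\cdot-k)-n_\alpha\one_{\Gamma+k}.$$
Each $h_k$ is neutral, with $\int|h_k|^2e^{|x-k|}\leq C_\ell\,p_0\,p_{k\alpha}$. Lemma~\ref{lem:neutral}, used with separation $1$, gives
\begin{equation}\label{eq:hk}
\Big\|\sum_kh_k\Big\|_\cC^2\leq C_\ell\,p_0N.
\end{equation}
Since $\norm{\theta_\ell}_\cC^2=C/\ell$, the covariance bounds of Step 2 show that, for $p_0$ small,
\begin{equation}\label{eq:n-comp}
\EE\norm{\lambda n'_\alpha-n_\alpha}_\cC^2\leq\frac{CN}\ell,\qquad\EE\Big|\int(\lambda n'_\alpha-n_\alpha)\Big|^2\leq CN.
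\end{equation}

Let $v$ be either $v_n$ or $v'$, so that $\norm{\nabla v}_{L^2}^2\leq C(N+N')$. The function $\widehat g_\alpha(v)-\widehat g_\alpha(0)$ belongs to $\dot H^1$, with gradient bounded by $\Lambda|\nabla v|$. Hence $|J_n(v)-J'(v)|\leq\Theta$, where
\begin{multline*}
\Theta=C\delta(N+N')+C\sum_\alpha\Big|\int(\lambda n'_\alpha-n_\alpha)\Big|\\
+C\Lambda\sqrt{N+N'}\sum_\alpha\norm{\lambda n'_\alpha-n_\alpha}_\cC.
\end{multline*}
Concavity of the $g_\alpha$ and maximality of $v_n$ give $J_n(v')\leq J_n(v_n)-\FM(v_n-v')$. It follows that
\begin{equation}\label{eq:macro-comp}
|\cM(n)-\cM'|\leq\Theta,\qquad\FM(v_n-v')\leq2\Theta.
\end{equation}
By~\eqref{eq:n-comp} and the choice of $\ell$, we have $\EE\Theta\leq C\delta N+C\sqrt N$. Combining~\eqref{eq:thin}, \eqref{eq:micro-comp} and~\eqref{eq:macro-comp}, we bound the quantity in Theorem~\ref{thm:main} by $C\delta N$ as soon as $N\geq\delta^{-2}$. As $\delta$ is arbitrary, the theorem is proved.\qed

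\subsubsection*{Step 4. Proof of the corollaries}
For the profile $\eta^2n(\eta\,\cdot)$, the mean number of dopants is a constant times $1/\eta$, the maximum is $\cM(n)/\eta$ and the maximizer is $v_n(\eta\,\cdot)$. Theorem~\ref{thm:main} gives the convergence of the energy in Corollary~\ref{cor:junction}. Let $U=V_\nu-v_n(\eta\,\cdot)$. Since $\Fo(V_\nu)\leq E(\nu)$, we have $\EE\norm{\nabla U}_{L^2}^2\leq C/\eta$. By Sobolev's inequality and scaling, for $\eta$ small,
$$\EE\norm{(\Pi_rU)(\cdot/\eta)}_{L^6}^2\leq C\delta,\qquad\EE\norm{((1-\Pi_r)U)(\cdot/\eta)}_{L^2}^2\leq Cr^2\eta^2.$$
Letting $\eta\to0$ and then $\delta\to0$ proves Corollary~\ref{cor:junction}.

For Corollary~\ref{cor:depletion}, fix $K\geq1$. Take the two species $\nu_\pm=\pm\theta_K$ and the profile $n_\pm=\max(\pm\sigma,0)$. By Lemma~\ref{lem:g}, $|g_\pm(u)\pm u|\leq C/K$ on $I$. As in~\eqref{eq:macro-comp}, $\cM(n)$ and $v_n$ converge when $K\to\infty$ to the maximum and the maximizer in the statement, the latter in $\dot H^1$. Let $\nu$ be the random defect for the profile $\eta^2n(\eta\,\cdot)$. Independence of the sites gives $\eta\,\EE\norm{\nu-\EE\nu}_\cC^2\leq C/K$, and the argument for~\eqref{eq:hk} gives $\eta\norm{\EE\nu-\sigma_\eta}_\cC^2\leq C_K\eta^2$. We apply Lemma~\ref{lem:lip} and Corollary~\ref{cor:junction}, and let first $\eta\to0$ and then $K\to\infty$.

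For Corollary~\ref{cor:bulk}, let $m=\max_I\sum_\alpha c_\alpha g_\alpha$, attained at $u$. Dropping the field energy gives $\cM(n)\leq pL^3m$. The test function $u\chi(\cdot/L)$ gives $\cM(n)\geq pL^3m-CL$. The claim now follows from Theorem~\ref{thm:main}.\qed

\section*{Appendix. Proof of Lemma~\ref{lem:response}}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

Let $\cA$ be the set of operators with a kernel bounded by $Ce^{-c|x-y|}$ for some $C,c>0$. It is an algebra. It is stable under adjoints, multiplication by bounded functions, and commutators with the coordinates $x_i$. Repeated indices $i$ are summed.

\subsubsection*{The cell problem}
Let $\gamma$ be a contour in the resolvent set of $H$ that encloses its negative spectrum. We use the Combes-Thomas estimate~\cite{ComTho}: for small $\kappa\in\R^3$ and $z\in\gamma$, the operator $e^{\kappa\cdot x}(z-H)^{-1}e^{-\kappa\cdot x}$ is uniformly bounded from $L^2$ to $H^2\subset L^\infty$, and by duality from $L^1$ to $L^2$. Consequently $(z-H)^{-1}B(z'-H)^{-1}\in\cA$, uniformly in $z,z'\in\gamma$, when $B=1$ or $B\in\cA$. Cauchy's formula, applied to each factor in $P=P\cdot P$ and $HP=(HP)\cdot P$, shows that $P,HP\in\cA$.

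The periodic operators with $\uTr(B^*B)<\infty$ form a Hilbert space, on which $\cL^{-1}$ is bounded, symmetric and non-negative. For periodic $\phi$, the norm of $\phi^\od$ in this space is at most $C\norm{\phi}_{L^2(\Gamma)}$. Hence~\eqref{eq:eM} has a unique minimizer of mean zero, which is linear in $\xi$. Let
$$\Phi_i=x_i+w_i,\qquad A_i=-\cL^{-1}\Phi_i^\od.$$
The Euler-Lagrange equation and the definition of $\eM$ combine into
\begin{equation}\label{eq:cell}
\int_\Gamma\nabla\Phi\cdot\nabla\Phi_i-4\pi\,\uTr(\Phi^\od A_i)=(\eM\xi)_i
\end{equation}
for all $\Phi=\xi\cdot x+\phi$ with $\phi\in H^1_{\rm per}$. Taking $\xi=0$ shows that $\Delta w_i\in L^2(\Gamma)$. Thus $w_i$ is bounded and $\Phi_i^\od\in\cA$. The formula
$$A_i=\frac1{2\pi\mathrm i}\oint_\gamma(z-H)^{-1}\Phi_i^\od(z-H)^{-1}\,dz$$
then gives $A_i\in\cA$. We also have $HA_i^{+-}=A_i^{+-}(HP)-\Phi_i^{+-}\in\cA$. All these operators have real kernels.

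Let $K_i(x,y)=P(x,y)\,[P,A_i](y,x)$. This kernel is periodic, bounded and exponentially decaying, and
\begin{equation}\label{eq:K}
\uTr(\Phi^\od A_i)=\uTr\big([\Phi,P][P,A_i]\big)=\int_\Gamma\int_{\R^3}\big(\Phi(x)-\Phi(y)\big)K_i(x,y)\,dy\,dx.
\end{equation}
For periodic $\Phi$ this is at most $C\norm{\Phi}_{L^1(\Gamma)}$. Therefore $\Delta w_i\in L^\infty$, and $w_i$ is Lipschitz.

In~\eqref{eq:K} we write $h=x-y$ and $\Phi(x)-\Phi(y)=\int_0^1h\cdot\nabla\Phi(y+th)\,dt$, and we change variables to $x'=y+th$. This gives $\uTr(\Phi^\od A_i)=\int_\Gamma\nabla\Phi\cdot m_i$, with the bounded periodic field
$$m_i(x')=\int_0^1\int_{\R^3}h\,K_i\big(x'+(1-t)h,\,x'-th\big)\,dh\,dt.$$
By~\eqref{eq:cell}, the field $\nabla\Phi_i-4\pi m_i$ is divergence-free, with mean $\eM\nabla x_i$. As is usual in homogenization~\cite{JKO}, we write
\begin{equation}\label{eq:flux}
\nabla\Phi_i-4\pi m_i-\eM\nabla x_i=\curl\psi_i.
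\end{equation}
Here $\psi_i$ is obtained by applying $\curl(-\Delta)^{-1}$ to the left side. It is periodic and belongs to $W^{1,4}(\Gamma)\subset L^\infty(\Gamma)$.

\subsubsection*{Proof of~\eqref{eq:A1} and~\eqref{eq:A2}: the response operator}
Let $f_i=\partial_iv$ and define
$$A^{+-}=A_i^{+-}f_iP,\qquad A=A^{+-}+(A^{+-})^*.$$
The bounds~\eqref{eq:A1} follow from~\eqref{eq:kernel} and from $A_i^{+-},HA_i^{+-},P,HP\in\cA$.

We write $B\simeq B'$ when $\norm{B-B'}_{\gS^2}\leq C\norm{\nabla^2v}_{L^2}$, and we recall that $\norm{\nabla^2v}_{L^2}\leq C\sqrt N/\ell$. By~\eqref{eq:kernel}, $f_iB\simeq Bf_i$ for each fixed $B\in\cA$. Hence $A\simeq f_iA_i$. Likewise
$$(\cL A)^{+-}=(HA_i^{+-})f_iP-A_i^{+-}f_i(HP)\simeq-f_i\Phi_i^{+-},$$
and taking adjoints we get $\cL A\simeq-f_i\Phi_i^\od$.

Taylor's formula in the kernel gives $[v,P]\simeq f_i[x_i,P]$, and $[f_iw_i,P]=f_i[w_i,P]+[f_i,P]w_i\simeq f_i[w_i,P]$. Therefore $[v^\sharp,P]\simeq f_i[\Phi_i,P]$ and $(v^\sharp)^\od\simeq f_i\Phi_i^\od$. This proves~\eqref{eq:A2}.

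\subsubsection*{Proof of~\eqref{eq:A3}: the polarization charge}
Let $V\in C_c^\infty$. All the errors below are bounded by $C\norm{\nabla V}_{L^2}\norm{\nabla^2v}_{L^2}$, and we denote equality up to such errors by $\approx$. Since $[P,A]\simeq[P,A_i]f_i$, we have by~\eqref{eq:kernel}
$$\int V\rho_A=\Tr\big([V,P][P,A]\big)\approx\iint\big(V(x)-V(y)\big)f_i(x)K_i(x,y)\,dx\,dy.$$
We make the same change of variables as after~\eqref{eq:K}, and replace $f_i(x'+(1-t)h)$ by $f_i(x')$. These two functions differ by at most $|h|\norm{\nabla f_i}_{L^2}$ in $L^2$, so
$$\int V\rho_A\approx\int f_i\,m_i\cdot\nabla V.$$
Next,
$$\int f_i\curl\psi_i\cdot\nabla V=-\int(\nabla f_i\times\psi_i)\cdot\nabla V\approx0,$$
and $f_i\nabla\Phi_i=\nabla v^\sharp-w_i\nabla f_i$. Inserting~\eqref{eq:flux}, we obtain
$$4\pi\int V\rho_A\approx\int\nabla V\cdot\big(\nabla v^\sharp-\eM\nabla v\big).$$
By duality this is~\eqref{eq:A3}, and the lemma is proved.\qed

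\end{document}
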